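\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\card}{card}

\title[Frequent hypercyclicity without invariant subsets]{A frequently hypercyclic operator without non-trivial closed invariant subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Frequent hypercyclicity, Invariant subset problem, Invariant measure}
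\subjclass{47A16, 47A15, 47A35}

\begin{document}

\begin{abstract}
We construct a frequently hypercyclic operator on $\ell^1$ for which every non-zero vector has a dense orbit. The operator is also mixing, and it has an ergodic probability measure with full support. The construction works on every separable complex Banach space containing a complemented copy of $\ell^1$. We deduce that all non-zero vectors of an operator can be reiteratively hypercyclic, and that operators without non-trivial closed invariant subsets can be disjoint frequently hypercyclic.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that two strong forms of hypercyclicity can hold for the same operator. The first asks that every non-zero orbit be dense or, equivalently, that $\{0\}$ and the whole space be the only non-empty closed invariant sets. After the counterexamples to the invariant subspace problem of Enflo \cite{En} and Read \cite{Re85}, Read \cite{Re88} obtained such operators on $\ell^1$ and on all separable spaces containing it as a complemented subspace. Grivaux and Roginskaya \cite{GrRo} extended this to many other non-reflexive spaces. The second is frequent hypercyclicity, due to Bayart and Grivaux \cite{BaGr}, which asks that one orbit spend a positive proportion of time in each non-empty open set. Background on both can be found in \cite{BaMa}.

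Little is known about the finer dynamics of operators of the first kind. The closest result is that of Grivaux \cite{Gr}, who proved that those of Read's type are weakly mixing. Operators without invariant subspaces on Hilbert space have been announced very recently (see \cite{H1}, \cite{H2} and their references), and our arguments are independent of that work. As far as we know, the following problem has not been answered on any Banach space.

\begin{question}\label{main-question}
Can an operator without non-trivial closed invariant subsets be frequently hypercyclic? Can it have an invariant probability measure other than $\delta_0$? Can it be mixing?
\end{question}

We answer all three parts positively with one operator (Theorem~\ref{main}). The usual tools are not available for this. The Frequent Hypercyclicity Criterion, unimodular eigenvectors and Gaussian invariant measures all produce non-zero bounded orbits (for the last, see Remark~\ref{moment}). Read's method, for its part, forces certain powers of the operator to imitate prescribed polynomials in it. A power has to preserve every invariant measure, which these polynomials have no reason to do.

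Our construction resembles the way in which Martin, Menet and Puig \cite{MMP} reconcile infinitely many constraints with positive density. In \cite[Lemma 2.2]{MMP} they thin out a sequence of sets so quickly that each one survives the deletion of neighbourhoods of all the later ones. In \cite[Section 4]{MMP} they write a dense sequence of targets into widely spaced blocks of the weights of two shifts, and the shifts remain frequently hypercyclic. Their lemma was later applied to hereditary frequent hypercyclicity in \cite{BGMM}. Here a similar deletion occurs in building the operator itself. Each step of our construction steers a large set of vectors to a target, but it disturbs one reference orbit only on a set of times of very small density. These times are deleted.

In Section 2, we give a criterion for frequent hypercyclicity and prove two lemmas on scalar sequences. The criterion is a form of approximation by periodic systems, an idea which is classical in ergodic theory \cite{AnKa} and has been used in linear dynamics in \cite{Me} and \cite{GMM}.

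In Section 3, which contains the main new argument, we show how to steer vectors while sparing the reference orbit. A first extension of a finite-dimensional operator gives every relevant vector many large coordinates in a basis of eigenvectors. A second extension lowers the moduli of these coordinates to any prescribed values, all at a common time.

In Section 4, we iterate these extensions. Three ingredients there are adapted from Read \cite{Re85,Re88} (see also \cite{GrRo}): approximating each target by infinitely many almost nilpotent vectors, the argument which excludes cancellation between them, and the way of absorbing a complementary summand. Section 5 lists some problems that remain.

We close this section with notation. Let $X$ be a separable Banach space and $\mathcal L(X)$ the space of its bounded operators. Scalars are complex unless stated otherwise. A vector $x$ is \emph{hypercyclic} for $T\in\mathcal L(X)$ if its orbit is dense. It is \emph{frequently}, \emph{upper frequently} or \emph{reiteratively hypercyclic} if, for each non-empty open set $U$, the set $\{t\ge0:T^tx\in U\}$ has positive lower density, upper density or upper Banach density, respectively. The same names apply to operators having such a vector. Operators $T_1,\dots,T_N$ are \emph{disjoint frequently hypercyclic} if some $(x,\dots,x)$ is frequently hypercyclic for $T_1\oplus\dots\oplus T_N$. We call $T$ \emph{mixing} if, for all non-empty open sets $U$ and $V$, we have $T^t(U)\cap V\neq\emptyset$ for all large $t$.

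An \emph{ergodic measure} is an invariant ergodic Borel probability measure. We write $\dens$ for the density of a periodic set of integers, $\T$ for the unit circle and $\Z_P$ for $\Z/P\Z$. The sum $E\oplus_1F$ carries the norm $\|e\|+\|f\|$.

\section{Frequent hypercyclicity and periodic approximation}

We begin with the criterion. The sets $\Omega_s$ in its proof play the role of the sets obtained by deletion in \cite[Lemma 2.2]{MMP}.

\begin{theorem}[Periodic Approximation Criterion]\label{criterion}
Let $X$ be a separable Banach space and let $(T_s)_{s\ge0}\subset\mathcal L(X)$ converge strongly to $T$. Let $u_s$ be a periodic point of $T_s$, and let $(\eps_s)_{s\ge1}$ be positive numbers with $\eps:=\sum_s\eps_s<1$. Suppose that
\begin{enumerate}
\item for every $s\ge1$,
\[\dens\{t\ge0:\|T_s^tu_s-T_{s-1}^tu_{s-1}\|>\eps_s\}\le\eps_s,\]
\item every $x$ with $\|x-u_0\|\le\eps$ is hypercyclic for $T$.
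\end{enumerate}
Then $T$ has an ergodic measure with full support and is frequently hypercyclic.
\end{theorem}

\begin{proof}
Choose periods $N_s$ of $u_s$ such that $N_{s-1}$ divides $N_s$. Let $\Omega$ be the closed subgroup of $\prod_s\Z_{N_s}$ generated by $\mathbf 1=(1,1,\dots)$, and let $\PP$ be its Haar probability measure. Translation by $\mathbf 1$ is ergodic on $(\Omega,\PP)$. Put
\[\Phi_s(\omega)=T_s^{\omega_s}u_s,\qquad
\Omega_s=\Omega\setminus\bigcup_{r>s}\{\|\Phi_r-\Phi_{r-1}\|>\eps_r\}.\]
By (1), $\PP(\Omega_s)\ge1-\sum_{r>s}\eps_r$. The sequence $(\Phi_r)$ converges on each $\Omega_s$, so it converges almost everywhere to a measurable map $\Phi$. Since $\sup_s\|T_s\|<\infty$, the identity $\Phi_s(\omega+\mathbf 1)=T_s\Phi_s(\omega)$ gives
\[\Phi(\omega+\mathbf 1)=T\Phi(\omega)\quad\text{almost everywhere.}\]
The law $\mu$ of $\Phi$ is therefore an ergodic measure for $T$.

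On $\Omega_0$, which has positive measure, we have $\|\Phi-u_0\|\le\eps$. By (2), the support of $\mu$ contains a hypercyclic vector. This support is closed and invariant, so it equals $X$. Birkhoff's ergodic theorem, applied to a countable base of open sets, shows that $\mu$-almost every vector is frequently hypercyclic.
\end{proof}

To verify (1), we will multiply the coordinates of the reference orbit by functions that equal $1$ most of the time. To verify (2), we will need every combination of translates of such a function to come close to $0$. The next lemma provides both.

\begin{lemma}\label{psi}
Let $0<\eta<1$ and $N\in\N$. There exist an integer $P$ coprime to $N$ and a function $\psi:\Z_P\to\R$ such that
\begin{enumerate}
\item $\card\{j:\psi(j)\ne1\}\le\eta P$,
\item $|\psi(j+1)-\psi(j)|\le\eta$ for all $j$,
\item for every $\xi\in\ell^1(\Z_P)$ there is $t$ with $\big|\sum_j\xi_j\psi(j+t)\big|\le\eta\|\xi\|_1$.
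\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha=\eta/8$ and $M=(1-2\alpha)/\alpha$, and fix $k\in\N$ with $(M^2+1)/k\le\eta^2$. Let $p$ be a large prime not dividing $N$. Take independent random variables $Z_i$, $i\in\Z_p$, with values $1,0,-M$ and probabilities $1-2\alpha,\alpha,\alpha$. They have mean zero.

For $B\subset\Z_p$ of cardinality $k$, let $\chi_B(s)$ be $1$ if $Z_{i+s}=0$ for all $i\in B$, and $0$ otherwise. If $i\ne i'$ lie outside $B$, the averages
\[\frac1p\card\{s:Z_s\ne1\},\qquad \frac1p\sum_s\chi_B(s),\qquad
\frac1p\sum_s\chi_B(s)Z_{i+s}Z_{i'+s}\]
have expectations $2\alpha$, $\alpha^k$ and $0$. Changing one variable changes each average by at most $c=2(k+2)M^2/p$. By McDiarmid's inequality \cite{Mc}, a function of $p$ independent variables with this property deviates from its mean by $\theta$ or more with probability at most $2\exp(-2\theta^2/(pc^2))$. For fixed $\theta$ this is exponentially small in $p$, and there are at most $3p^{k+2}$ averages. For large $p$ we can thus fix a realization in which averages of the first kind are at most $\eta/2$, those of the second kind are at least $\alpha^k/2$, and those of the third kind have modulus at most $\alpha^k/(2k)$.

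Let $\xi'\in\ell^1(\Z_p)$ have norm $1$, and let $B$ index $k$ of its coordinates of largest modulus. Then $\sum_{i\notin B}|\xi_i'|^2\le1/k$. Expanding the square gives
\[\frac1p\sum_s\chi_B(s)\Big|\sum_i\xi'_iZ_{i+s}\Big|^2
\le\frac{M^2}{kp}\sum_s\chi_B(s)+\frac{\alpha^k}{2k}
\le\frac{\eta^2}p\sum_s\chi_B(s).\]
By homogeneity, we obtain
\begin{equation}\label{Zsmall}
\min_s\Big|\sum_i\xi'_iZ_{i+s}\Big|\le\eta\|\xi'\|_1\qquad(\xi'\in\ell^1(\Z_p)).
\end{equation}

Choose an integer $b\ge(M+1)/\eta$ coprime to $N$, let $P=pb$, and define
\[\psi(ib+a)=(1-a/b)Z_i+(a/b)Z_{i+1}\qquad(0\le a<b).\]
Then (1) and (2) hold. Given $\xi$, there is $\xi'$ with $\|\xi'\|_1\le\|\xi\|_1$ such that $\sum_j\xi_j\psi(j+sb)=\sum_i\xi_i'Z_{i+s}$ for all $s$. Hence (3) follows from \eqref{Zsmall}.
\end{proof}

We also need a weak form of Tur\'an's first main theorem on power sums \cite{Tu}. We include the standard proof.

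\begin{lemma}\label{turan}
Let $0<\kappa<1$ and $n,P\in\N$ with $n\le\kappa P$. If $\sigma(i)=\sum_{\nu=1}^na_\nu\zeta_\nu^i$ with distinct $\zeta_\nu\in\T$, then
\[\max_{1\le i\le P}|\sigma(i)|\le(\kappa^{-\kappa}e^{2\kappa})^P\max_{1\le i\le n}|\sigma(i)|.\]
\end{lemma}

\begin{proof}
Fix $1\le i\le P$. Let $q(z)=\sum_{k<n}c_k\prod_{\nu=1}^k(z-\zeta_\nu)$ be the Newton polynomial interpolating $z^{i-1}$ at $\zeta_1,\dots,\zeta_n$. The divided difference $c_k$ is a sum of $\binom{i-1}{k}$ monomials in $\zeta_1,\dots,\zeta_{k+1}$. The moduli of the coefficients of $q$ therefore add up to at most
\[\sum_{k<n}2^k\binom Pk\le\kappa^{-\kappa P}(1+2\kappa)^P\le(\kappa^{-\kappa}e^{2\kappa})^P.\]
The result follows from $\sigma(i)=\sum_\nu a_\nu\zeta_\nu q(\zeta_\nu)$.
\end{proof}

\section{Extensions of finite-dimensional operators}

The following notion describes one step of the construction.

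\begin{definition}
A \emph{system} $(E,A,u)$ consists of a non-zero finite-dimensional normed space $E$, an operator $A\in\mathcal L(E)$ and a periodic point $u$ of $A$. It is \emph{periodic} if $A^N=\Id$ for some $N\in\N$.

Let $\tau\in\N$ and $\eps>0$. A \emph{$(\tau,\eps)$-extension} of a system $(E,A,u)$ is a periodic system $(E',A',u')$, where $E'=E\oplus_1F$ and $F=\ell^1(I)$ for a finite set $I$, such that
\begin{enumerate}
\item[(E1)] $\|(A')^te-A^te\|\le\eps\|e\|$ for $e\in E$ and $0\le t\le\tau$,
\item[(E2)] $\|(A')^tf\|\le(4+\eps)\|f\|$ for $f\in F$ and $0\le t\le\tau$,
\item[(E3)] $\dens\{t\ge0:\|(A')^tu'-A^tu\|>\eps\}\le\eps$.
\end{enumerate}
\end{definition}

It suffices to check (E2) on the canonical basis of $F$. In particular, a $(\tau,\eps_2)$-extension of a $(\tau,\eps_1)$-extension is a $(\tau,\eps_1+\eps_2)$-extension.

If $A^N=\Id$, then $E$ has a basis $v_1,\dots,v_d$ of norm-one eigenvectors. Once such a basis is fixed, we write $|\sum_i c_iv_i|_1=\sum_i|c_i|$. Thus $\|e\|\le|e|_1=|Ae|_1$. Both of our extensions are obtained by lifting an approximate periodic orbit of $A$ to an exact one.

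\begin{lemma}\label{cycle}
Let $E$, $A$ and $v_1,\dots,v_d$ be as above, let $\tau\in\N$ and $H>0$. Let $E'\supset E$ be a normed space with a basis $b_j=\Psi(j)+g_j$, $j\in\Z_P$, where $\Psi(j)\in E$. Suppose that
\begin{enumerate}
\item $|\Psi(j)|_1\le H$ and $|\Psi(j+1)-A\Psi(j)|_1\le1/(2\tau)$ for all $j$,
\item for each $i\le d$ there is $j_i$ such that $\Psi(j_i)=\pm Hv_i$, $g_{j_i}=0$ and $\|g_{j_i+t}\|\le1$ for $0\le t\le\tau$.
\end{enumerate}
Define $R\in\mathcal L(E')$ by $Rb_j=b_{j+1}$. Then, for $0\le t\le\tau$, $e\in E$ and $j\in\Z_P$,
\[\|R^te-A^te\|\le\frac{3}{2H}|e|_1\qquad\text{and}\qquad\|R^tg_j-g_{j+t}\|\le2.\]
\end{lemma}

\begin{proof}
By (1), $\|\Psi(j+t)-A^t\Psi(j)\|\le1/2$. Since $\Psi(j_i)=b_{j_i}$, the vector
\[(R^t-A^t)\Psi(j_i)=g_{j_i+t}+\Psi(j_i+t)-A^t\Psi(j_i)\]
has norm at most $3/2$. This proves the first estimate for $e=v_i$, and hence for all $e$. The second follows from the first and
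\[R^tg_j-g_{j+t}=\big(\Psi(j+t)-A^t\Psi(j)\big)-(R^t-A^t)\Psi(j).\qedhere\]
\end{proof}

The target will lie in a nilpotent summand.

\begin{definition}
A system $(G,B,u)$ is \emph{split} if $G=E\oplus Y$ algebraically, where $E$ and $Y$ are invariant, $(E,B|_E,u)$ is a periodic system, and $Y$ has a basis $y_0,\dots,y_{m-1}$ with $By_j=y_{j+1}$ for $j<m-1$ and $By_{m-1}=0$. We denote by $Q$ the projection onto $E$ along $Y$. On an extension $G\oplus_1F$, we let $Q$ vanish on $F$.
\end{definition}

\begin{proposition}\label{amplify}
Let $(G,B,u)$ be a split system, $y\in Y$, $\tau\in\N$ and $0<\eps<1$. There exist a $(\tau,\eps)$-extension $(E',A',u')$ and a basis $(V_\zeta)$ of $E'$ consisting of eigenvectors of $A'$ with the following property. For every $x=\sum x_\zeta V_\zeta$ satisfying
\begin{equation}\label{good}
\|x\|\le1/\eps\quad\text{and}\quad\|Qx\|\ge\eps,
\end{equation}
there are numbers $0\le r_\zeta\le|x_\zeta|$ such that every $x'=\sum x'_\zeta V_\zeta$ with $|x'_\zeta|=r_\zeta$ for all $\zeta$ satisfies $\|(A')^kx'-y\|<\eps$ for some $k\ge0$.
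\end{proposition}

\begin{proof}
Let $A=B|_E$ and $A^N=\Id$, and fix a basis $v_1,\dots,v_d$ of $E$ of norm-one eigenvectors. Multiplying the $y_j$ by a common constant, we may assume that $\|y_j\|\le1$. Let $\rho=2^{1/\tau}$. Choose $H\ge\max\{1,|u|_1/\eps\}$ such that $3|Qg|_1\le\eps H\|g\|$ for all $g\in G$. Fix a multiple $l$ of $N$ with $l\ge\max\{2\tau H,m\}$, and an integer $q\ge2/\eps$.

The last parameter is a multiple $L>(2d+3)l$ of $N$, which will tend to infinity. Put $P=qL$ and represent $\Z_P$ by the integers of $[-L,P-L)$.

\smallskip
\emph{Step 1: the extension.} Let $\phi:[-L,P-L]\to E$ be the piecewise affine function with nodes
\begin{gather*}
\phi(-L)=\phi(l)=0,\qquad \phi(2il)=Hv_i,\quad\phi((2i+1)l)=0\quad(1\le i\le d),\\
\phi((2d+2)l)=\phi(P-L-l)=u/\eps,\qquad\phi(P-L)=0.
\end{gather*}
Put $\Psi(j)=A^j\phi(j)$ and $j_i=2il$. Let $I$ consist of the integers of $[-L,P-L)$ other than $0,\dots,m-1$ and $j_1,\dots,j_d$. We regard $E'=G\oplus_1\ell^1(I)$ as a subspace of $G\oplus_1\ell^1(\Z)$, and write $(f_j)$ for the canonical basis of $\ell^1(\Z)$. Define
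\[\beta_j=\begin{cases}\rho^{L+j}&\text{if }-L\le j<0,\\ \rho^L&\text{if }0\le j<m,\\ 1&\text{otherwise,}\end{cases}
\qquad
g_j=\begin{cases}\beta_jf_j&\text{if }j\in I,\\ \beta_jy_j&\text{if }0\le j<m,\\ 0&\text{otherwise.}\end{cases}\]
The span of the vectors $b_j=\Psi(j)+g_j$ contains each $b_{j_i}=Hv_i$, hence $E$, hence each $g_j$. As $\dim E'=P$, these vectors form a basis. Let $A'b_j=b_{j+1}$ and $u'=\eps b_0$. The hypotheses of Lemma~\ref{cycle} hold by the choice of $l$.

Let $t\le\tau$. The lemma gives $\|((A')^t-B^t)Qg\|\le\eps\|g\|/2$ for $g\in G$. The vector $(A')^ty_j=\rho^{-L}b_{j+t}$ equals $B^ty_j$ if $j+t<m$. Otherwise it has norm at most $\rho^{-L}(H+1)$, while $B^ty_j=0$. So (E1) holds for large $L$.

We have $\|g_j\|\le\beta_j$ and $1\le\beta_{j+1}\le\rho\beta_j$ for all $j\in\Z_P$. For $j\in I$, the lemma then gives $\|(A')^tf_j\|\le(\beta_{j+t}+2)/\beta_j\le4$, which proves (E2).

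If $t\equiv j\pmod P$ with $(2d+2)l\le j\le P-L-l$, then $(A')^tu'=A^tu+\eps f_j$. The remaining $t$ have density at most $2L/P\le\eps$, which proves (E3).

\smallskip
\emph{Step 2: many coordinates are large.} For $\zeta^P=1$, let
\[V_\zeta=\rho^{-L}\sum_{j\in\Z_P}\zeta^{-j}b_j.\]
These vectors form a basis, and $A'V_\zeta=\zeta V_\zeta$. Fix $0<\kappa<1/q$ so small that $\kappa^{-\kappa}e^{2\kappa}\rho^\kappa<\rho^{1/q}$. We claim that, for large $L$ and every $x$ satisfying \eqref{good}, the set
\[\Lambda(x)=\{\zeta:|x_\zeta|\ge P\}\]
has more than $\kappa P$ elements.

Let $\sigma(i)=\sum_\zeta x_\zeta\zeta^i$, so that $x=\rho^{-L}\sum_j\sigma(-j)b_j$. For $1\le i\le L$, the coefficient of $f_{-i}$ in $x$ is $\rho^{-i}\sigma(i)$. Moreover, $Qx=\rho^{-L}\sum_j\sigma(-j)\Psi(j)$. Thus \eqref{good} implies
\[|\sigma(i)|\le\frac{\rho^i}{\eps}\quad(1\le i\le L),\qquad
\max_{1\le i\le P}|\sigma(i)|\ge\frac{\eps\rho^{L}}{PH}.\]
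The terms with $\zeta\notin\Lambda(x)$ contribute at most $P^2$ to $|\sigma(i)|$. If $\card\Lambda(x)\le\kappa P$, we apply Lemma~\ref{turan} to the remaining terms, if there are any, and get
\[\frac{\eps\rho^{P/q}}{PH}\le P^2+(\kappa^{-\kappa}e^{2\kappa})^P\Big(\frac{\rho^{\kappa P}}\eps+P^2\Big).\]
By the choice of $\kappa$, this fails for large $P$. The claim follows.

\smallskip
\emph{Step 3: choice of the moduli.} The function
\[V(z)=\sum_{j=0}^{m-1}z^{-j}y_j+\sum_{i\ge1}(z/\rho)^if_{-i}\]
is holomorphic on $0<|z|<\rho$ and does not depend on $L$. We have
\begin{equation}\label{field}
\max_{\zeta^P=1}\|V_\zeta-V(\zeta)\|\le\rho^{-L}\Big(P(H+1)+\frac1{\rho-1}\Big)\xrightarrow[L\to\infty]{}0.
\end{equation}

Suppose that, for infinitely many $L$, some $x^{(L)}$ satisfying \eqref{good} admits no suitable family $(r_\zeta)$. Passing to a subsequence, we may assume that $\Lambda(x^{(L)})$ converges in the Hausdorff metric to a compact set $\Lambda\subset\T$. By Step 2 and the equidistribution of the $P$-th roots of unity, every closed neighbourhood of $\Lambda$ has normalized Lebesgue measure at least $\kappa$. The same is then true of $\Lambda$, so $\Lambda$ is uncountable. We can therefore choose a multiplicatively independent sequence $(\lambda_\nu)_{\nu\ge1}$ in $\Lambda$, since only countably many points are excluded at each stage.

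We now use a standard argument on holomorphic eigenvector fields \cite{GoSh}. If a continuous functional $x^*$ annihilates every $V(\lambda_\nu)$, then $x^*\circ V$ vanishes identically. Its Laurent coefficients vanish, so $x^*$ annihilates $Y$. By the Hahn--Banach theorem, there are $a_1,\dots,a_n\in\C$ with
\[\Big\|\sum_{\nu=1}^na_\nu V(\lambda_\nu)-y\Big\|<\frac\eps2.\]
By Kronecker's theorem, the points $(\lambda_1^k,\dots,\lambda_n^k)$, $k\ge0$, are dense in $\T^n$. Hence, whenever $|c_\nu|=|a_\nu|$ for all $\nu$, there is $k\ge0$ such that
\begin{equation}\label{kronecker}
\Big\|\sum_{\nu=1}^nc_\nu\lambda_\nu^kV(\lambda_\nu)-y\Big\|<\frac\eps2.
\end{equation}
By compactness, we can take $k\le k_0$ with $k_0$ independent of $(c_\nu)$.

Choose $\zeta_\nu\in\Lambda(x^{(L)})$ such that $\zeta_\nu\to\lambda_\nu$ as $L\to\infty$. For large $L$, the points $\zeta_1,\dots,\zeta_n$ are distinct and $|a_\nu|\le P\le|x^{(L)}_{\zeta_\nu}|$. By \eqref{field}, we also have
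\[\sum_{\nu=1}^n|a_\nu|\,\|\zeta_\nu^kV_{\zeta_\nu}-\lambda_\nu^kV(\lambda_\nu)\|<\frac\eps2\qquad(0\le k\le k_0).\]
Set $r_{\zeta_\nu}=|a_\nu|$, and $r_\zeta=0$ for all other $\zeta$. By \eqref{kronecker}, this family is suitable for $x^{(L)}$, a contradiction. Every sufficiently large $L$ thus gives the required extension.
\end{proof}

The second extension brings the moduli down to the values $r_\zeta$. As in a disjointness problem, one exponent has to serve several operators at once. We arrange this by giving them coprime periods.

\begin{proposition}\label{lower}
Let $(E,A,u)$ be a periodic system with a basis $v_1,\dots,v_d$ of eigenvectors, $\tau\in\N$ and $0<\eps<1$. There exists a $(\tau,\eps)$-extension $(E\oplus_1F,A',u')$ with the following property. Let $x=\sum x_iv_i$ with $\|x\|\le1/\eps$, let $f\in F$, and let $0\le r_i\le|x_i|$. Then there is $x'=\sum x_i'v_i$ with $|x_i'|=r_i$ such that, for every $k\ge0$, some $t\ge0$ satisfies
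\[\|(A')^t(x+f)-A^kx'\|\le\eps+3\|f\|.\]
\end{proposition}

\begin{proof}
We may assume that $\|v_i\|=1$. Write $Av_i=\zeta_iv_i$, $A^N=\Id$ and $\delta=1/(2\tau)$. Choose $h\ge1$ such that $|u|_1\le\eps h$ and $2|e|_1\le\eps^2h\|e\|$ for all $e\in E$.

Apply Lemma~\ref{psi} $d$ times with $\eta=\min\{\eps/d,\delta/h\}$, and multiply the resulting functions by $h$. This gives functions $\psi_i:\Z_{P_i}\to\R$, where $N,P_1,\dots,P_d$ are pairwise coprime. Let $H_i=\max|\psi_i|\ge h$ be attained at $j_i$. Let $F_i=\ell^1(\Z_{P_i}\setminus\{j_i\})$, with canonical basis $(f_{i,j})_j$, and put $f_{i,j_i}=0$. Let $F=F_1\oplus_1\dots\oplus_1F_d$. The vectors
\[b_{i,j}=\psi_i(j)v_i+f_{i,j}\qquad(1\le i\le d,\ j\in\Z_{P_i})\]
form a basis of $E\oplus_1F$. Writing $u=\sum u_iv_i$, we define
\[A'b_{i,j}=\zeta_ib_{i,j+1}\qquad\text{and}\qquad u'=\frac1h\sum_iu_ib_{i,0}.\]

This system is periodic. Apply Lemma~\ref{cycle} to the identity of $\C v_i$ and the basis $(b_{i,j})_j$ of $\C v_i\oplus_1F_i$. For $t\le\tau$, it gives $\|(A')^tv_i-A^tv_i\|\le3/(2h)$ and $\|(A')^tf_{i,j}\|\le3$. This proves (E1) and (E2). Outside a set of $t$ of density at most $\eps$, we have $\psi_i(t)=h$ for all $i$, and then $\|(A')^tu'-A^tu\|\le|u|_1/h\le\eps$. This proves (E3).

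Now write $x+f=\sum_{i,j}\xi_{i,j}b_{i,j}$ and put $\Xi_i=\sum_j|\xi_{i,j}|$. The numbers $\xi_{i,j}$ with $j\ne j_i$ are the coordinates of $f$. From $x_i=\sum_j\xi_{i,j}\psi_i(j)$ and the choice of $j_i$, we get $|\xi_{i,j_i}|\le|x_i|/h+\sum_{j\ne j_i}|\xi_{i,j}|$. Therefore
\begin{equation}\label{mass}
\sum_i\Xi_i\le2\|f\|+\frac{|x|_1}h\le2\|f\|+\frac\eps2.
\end{equation}
The function $\theta_i(t)=\sum_j\xi_{i,j}\psi_i(j+t)$ has period $P_i$, and Lemma~\ref{psi} gives
\[\theta_i(0)=x_i,\qquad|\theta_i(t+1)-\theta_i(t)|\le\delta\Xi_i,\qquad\min_t|\theta_i(t)|\le\delta\Xi_i.\]
Let $t_i\ge0$ be the first time at which $|\theta_i|\le r_i+\delta\Xi_i$. Then $|\theta_i(t_i)|\ge r_i$, so there is $x_i'$ with $|x_i'|=r_i$ and $|x_i'-\theta_i(t_i)|\le\delta\Xi_i$.

Given $k$, choose $t\ge0$ with $t\equiv k\pmod N$ and $t\equiv t_i\pmod{P_i}$ for all $i$. Then
\[(A')^t(x+f)=\sum_i\zeta_i^k\Big(\theta_i(t_i)v_i+\sum_j\xi_{i,j}f_{i,j+t}\Big).\]
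The distance from this vector to $A^kx'$ is at most $(1+\delta)\sum_i\Xi_i$. By \eqref{mass}, this is at most $3\|f\|+\eps$.
\end{proof}

Together, the two propositions give the inductive step.

\begin{theorem}\label{step}
Let $(G,B,u)$ be a split system, $y\in Y$, $\tau\in\N$ and $0<\eps<1$. There exists a $(\tau,\eps)$-extension $(G\oplus_1F,A',u')$ such that, whenever $x=g+f\in G\oplus_1F$ satisfies \eqref{good}, there is $t\ge0$ with
\[\|(A')^tx-y\|\le\eps+3\|f\|.\]
\end{theorem}

\begin{proof}
Proposition~\ref{amplify}, with $\eps/2$, gives an extension on a space $G\oplus_1F_1$ and a basis $(V_\zeta)$. Apply Proposition~\ref{lower}, with $\eps/2$, to this system and this basis. We obtain a $(\tau,\eps)$-extension of $(G,B,u)$ with $F=F_1\oplus_1F_2$.

Let $x=g+f_1+f_2$ satisfy \eqref{good}. Then so does $g+f_1$, and the first proposition provides numbers $r_\zeta$ for it. The second provides a vector $x'$ whose coordinates have these moduli. The orbit of $x'$ in the first extension contains a point within $\eps/2$ of $y$, and some $(A')^tx$ lies within $\eps/2+3\|f_2\|$ of that point.
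\end{proof}

\section{Examples}

We can now answer Question~\ref{main-question}. The theorem applies, for instance, to $\ell^1$ and to $L^1[0,1]$.

\begin{theorem}\label{main}
Let $X$ be a separable complex Banach space containing a complemented copy of $\ell^1$. There exists $T\in\mathcal L(X)$ such that
\begin{enumerate}
\item every non-zero vector is hypercyclic for $T$,
\item $T$ has an ergodic measure with full support and is frequently hypercyclic,
\item $T$ is mixing.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\ell^1$ is isomorphic to $\ell^1\oplus\ell^1$, we may assume that $X=\ell^1\oplus_1W$ with $W$ infinite-dimensional. Let $(e_i)_{i\ge1}$ be the canonical basis of $\ell^1$. By Markushevich's theorem \cite[Section 1.f]{LiTz}, $W$ has a biorthogonal system $(w_n,w_n^*)_{n\ge1}$ in which the $w_n$ have norm one and dense span, and the $w_n^*$ separate points. We extend $w_n^*$ by zero on $\ell^1$. Fix a dense sequence $(z_k)_{k\ge1}$ in $X$ with
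\[z_k\in\operatorname{span}\{e_1,\dots,e_k,w_1,\dots,w_{k-1}\}.\]
Every non-empty open set contains $z_k$ for infinitely many $k$.

List the pairs $(n,k)$ with $n\ge1$ and $0\le k\le n$ by increasing $n$ and then by decreasing $k$:
\[(1,1),\ (1,0),\ (2,2),\ (2,1),\ (2,0),\ (3,3),\ \dots\]
Let $\langle n,k\rangle$ be the position of $(n,k)$ in this list, and let $(n(s),k(s))$ be the $s$-th pair. Stage $\langle n,k\rangle$ will treat the target $z_k$ if $k\ge1$, and will absorb $w_n$ if $k=0$.

\smallskip
\emph{Step 1: the induction.} We construct periodic systems $(E_s,A_s,u_s)$, with $A_s^{N_s}=\Id$, where $E_s\subset X$ is spanned by initial segments of $(e_i)$ and $(w_i)$. We also construct integers $m_k\ge1$ and linear maps $J_k$ from $\ell^1(\{0,\dots,m_k-1\})$ into $X$. We denote by $(a_j)$ the canonical basis of this domain and by $S_k$ its nilpotent shift, so that $S_ka_j=a_{j+1}$ for $j<m_k-1$ and $S_ka_{m_k-1}=0$.

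Start with $E_0=\C e_1$, $A_0=\Id$, $u_0=e_1$, $N_0=1$, $\tau_0=0$, $m_0=1$ and $J_0=0$. At stage $s=\langle n,k\rangle$, choose an integer $\tau_s>\tau_{s-1}$ such that
\begin{equation}\label{tau}
\tau_s\ge N_{s-1}+m_l\quad\text{for every $m_l$ defined before stage $s$.}
\end{equation}
If $k=n$, then $z_n\in E_{s-1}$, because the stages with first index $i<n$ will have absorbed $w_i$ and at least one further vector of $(e_j)$. In this case choose an integer $m_n\ge1+n\tau_s\sup_j\|A_{s-1}^jz_n\|$ and set
\[J_na_j=n\Big(1-\frac j{m_n}\Big)A_{s-1}^jz_n\qquad(0\le j<m_n).\]
Evaluating on each $a_j$, we find that
\begin{equation}\label{intertwine}
\|J_nS_n^t-A_{s-1}^tJ_n\|\le1\qquad(s=\langle n,n\rangle,\ 0\le t\le\tau_s).
\end{equation}
In all cases, put
\[C_s=1+\max_{l\le n}\|J_l\|+\sum_{i\le n}\|w_i^*\|\qquad\text{and}\qquad\eps_s=\frac{2^{-s-2}}{C_s}.\]

If $k\ge1$, let $D_s$ be the span of the next $m_k$ unused vectors $e_i$. If $k=0$, let $D_s=\C w_n$. Identify $D_s$ isometrically with the domain of $J_k$, and put
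\[G_s=E_{s-1}\oplus D_s,\qquad Y_s=\{a+J_ka:a\in D_s\}.\]
Then $G_s=E_{s-1}\oplus Y_s$. Define $B_s$ on $G_s$ by
\[B_s|_{E_{s-1}}=A_{s-1},\qquad B_s(a+J_ka)=S_ka+J_kS_ka.\]
The system $(G_s,B_s,u_{s-1})$ is split, and
\begin{equation}\label{Bpower}
B_s^ta=S_k^ta+J_kS_k^ta-A_{s-1}^tJ_ka\qquad(a\in D_s,\ t\ge0).
\end{equation}
Let $y^{(s)}=0$ if $k=0$. If $k\ge1$, let $y^{(s)}=(a_0+J_ka_0)/k\in Y_s$, so that
\begin{equation}\label{target}
\|y^{(s)}-z_k\|=1/k\qquad\text{and}\qquad B_s^{m_k}y^{(s)}=0.
\end{equation}
Apply Theorem~\ref{step} with $y^{(s)}$, $\tau_s$ and $\eps_s$, and realize the new summand $F_s$ as the span of the next unused vectors $e_i$. This defines $(E_s,A_s,u_s)$, with $E_s=G_s\oplus_1F_s$. We write $Q_s$ for the projection of $E_s$ onto $E_{s-1}$ along $Y_s\oplus F_s$.

\smallskip
\emph{Step 2: the operator.} We have $\eps_{s+1}\le\eps_s/2$ and $2\eps_sC_s=2^{-s-1}\le1/4$. Adding up the estimates (E1), we obtain, for $r\ge s$,
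\begin{align}
\|A_r^tx-B_s^tx\|&\le2\eps_s\|x\|&&(x\in G_s,\ t\le\tau_s),\label{closeB}\\
\|A_r^tx-A_s^tx\|&\le2\eps_{s+1}\|x\|&&(x\in E_s,\ t\le\tau_{s+1}).\label{closeA}
\end{align}
For $x\in X$, let $x_{D_s}$, $x_{F_s}$ and $\pi_sx$ be the coordinate projections of $x$ onto $D_s$, $F_s$ and $E_s$. Note that $\|\pi_s\|\le1+\sum_{i\le n(s)}\|w_i^*\|$. We claim that, for $r\ge s$, $k=k(s)$ and $t\ge1$,
\begin{align}
\|A_r^tx_{F_s}\|&\le5\|x_{F_s}\|&&\text{if }t\le\tau_s,\label{onF}\\
\|A_r^tx_{D_s}\|&\le2^{-s-1}\|x\|&&\text{if }k=0\text{ and }t\le\tau_s,\label{onW}\\
\|A_r^tx_{D_s}\|&\le3\|x_{D_s}\|&&\text{if }k\ge1\text{ and }t\le\tau_{\langle k,k\rangle}.\label{onD}
\end{align}
Indeed, \eqref{onF} follows from (E2) and \eqref{closeA}. If $k=0$, then $B_s$ vanishes on $D_s$ and $\|x_{D_s}\|\le C_s\|x\|$, so \eqref{closeB} gives \eqref{onW}. For \eqref{onD}, let $a\in D_s$ and $p=\langle k,k\rangle\le s$. Since $J_ka\in E_{p-1}$, \eqref{closeA} gives
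\[\|A_{s-1}^tJ_ka-A_{p-1}^tJ_ka\|\le2\eps_pC_p\|a\|\le\|a\|/4.\]
By \eqref{intertwine} and \eqref{Bpower}, we get $\|B_s^ta\|\le9\|a\|/4$. Now \eqref{closeB} gives \eqref{onD}.

Taking $t=1$, we see that the operators $T_r=A_r\pi_r$ satisfy $\|T_r\|\le6$. By \eqref{closeA}, they converge on the dense subspace $\bigcup_sE_s$. They therefore converge strongly to some $T\in\mathcal L(X)$, and $T^tx=\lim_rA_r^t\pi_rx$ for all $x\in X$ and $t\ge1$.

\smallskip
\emph{Step 3: comparison of $T$ with $A_s$.} For $x\in X$ and $s\ge1$, define
\begin{align*}
\Theta_sx&=\pi_sx-\sum_{r>s,\ 1\le k(r)\le n(s)}J_{k(r)}x_{D_r},\\
\gamma_s(x)&=2^{-s}\|x\|+\sum_{r>s}\|x_{F_r}\|+\sum_{r>s,\ k(r)\ge1}\|x_{D_r}\|.
\end{align*}
The blocks in these sums are disjointly supported in $\ell^1$. Hence $\Theta_sx\in E_s$, $\|\Theta_sx\|\le C_s\|x\|$ and $\gamma_s(x)\to0$. We claim that
\begin{equation}\label{compare}
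\|T^tx-A_s^t\Theta_sx\|\le5\gamma_s(x)\qquad\text{if }\max_{l\le n(s)}m_l\le t\le\tau_{s+1}.
\end{equation}
To see this, take $p>s$ and split $A_p^t\pi_px$ along the blocks.
\begin{itemize}
\item By \eqref{closeA}, $\|A_p^t\pi_sx-A_s^t\pi_sx\|\le2\eps_{s+1}C_s\|x\|\le2^{-s-2}\|x\|$.
\item By \eqref{onF}, a block $F_r$ with $s<r\le p$ contributes at most $5\|x_{F_r}\|$.
\item By \eqref{onW}, the blocks $D_r$ with $s<r\le p$ and $k(r)=0$ contribute at most $2^{-s-1}\|x\|$ in total.
\item If $s<r\le p$ and $k=k(r)>n(s)$, then $\langle k,k\rangle\ge s+1$. By \eqref{onD}, the block $D_r$ contributes at most $3\|x_{D_r}\|$.
\item If $s<r\le p$ and $1\le k=k(r)\le n(s)$, then $S_k^t=0$. For $a=x_{D_r}$, \eqref{Bpower} becomes $B_r^ta=-A_{r-1}^tJ_ka$. By \eqref{closeB} and \eqref{closeA},
\[\|A_p^ta+A_s^tJ_ka\|\le(2\eps_r+2\eps_{s+1}C_s)\|a\|\le\|a\|.\]
\end{itemize}
Adding these estimates and letting $p\to\infty$ proves \eqref{compare}.

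\smallskip
\emph{Step 4: absence of cancellation.} Let $x\ne0$ and $k\ge1$. We show that
\begin{equation}\label{nocancel}
\|Q_s\Theta_sx\|\ge\eps_s\quad\text{for infinitely many $s$ with $k(s)=k$.}
\end{equation}
Let $s=\langle n,k\rangle$. Since $Q_sa=-J_ka$ for $a\in D_s$, we have
\begin{equation}\label{head}
Q_s\Theta_sx=\pi_{s-1}x-\sum_{r\ge s,\ 1\le k(r)\le n}J_{k(r)}x_{D_r}.
\end{equation}
Suppose that this vector has norm less than $\eps_s$ for all large $n$. The sum in \eqref{head} belongs to $E_{\langle n,n\rangle-1}$. It therefore has no component in the blocks $D_{\langle n,l\rangle}$ with $k<l\le n$, all of which lie in $E_{s-1}\cap\ell^1$. It follows that
\begin{equation}\label{tiny}
\sum_{l=k+1}^n\|x_{D_{\langle n,l\rangle}}\|\le\eps_{\langle n,k\rangle}\quad\text{for all large $n$.}
\end{equation}
Now split the sum in \eqref{head} according to whether $k(r)\le k$ or $k(r)>k$. In the second case $n(r)>n$, and we use \eqref{tiny} with $n(r)$ in place of $n$. For large $n$, this gives
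\[\|\pi_{s-1}x\|\le\eps_s+\gamma_{s-1}(x)\max_{l\le k}\|J_l\|+C_s\sum_{r>s}\eps_r.\]
The last term is at most $2^{-s-2}$, so the right-hand side tends to $0$ as $n\to\infty$. Consequently all the $\ell^1$-coordinates of $x$ and all the numbers $w_i^*(x)$ vanish. Hence $x=0$, a contradiction.

\smallskip
\emph{Step 5: proof of (1) and (2).} Let $x\ne0$ and $k\ge1$. Take a large $s$ as in \eqref{nocancel}, with $2^{s+2}\ge\|x\|$. Then $\|\Theta_sx\|\le1/\eps_s$, and the component of $\Theta_sx$ in $F_s$ is $x_{F_s}$. By Theorem~\ref{step}, there is $t$ with
\[\|A_s^t\Theta_sx-y^{(s)}\|\le\eps_s+3\|x_{F_s}\|.\]
We may change $t$ modulo $N_s$, so by \eqref{tau} we can take it in the range where \eqref{compare} holds. Using \eqref{target}, we get
\[\|T^tx-z_k\|\le5\gamma_s(x)+\eps_s+3\|x_{F_s}\|+1/k.\]
Letting $s\to\infty$, we see that the distance from $z_k$ to the orbit of $x$ is at most $1/k$. As $k$ is arbitrary, the orbit is dense. This proves (1).

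We have $\sum_s\eps_s\le1/4$ and $\|u_0\|=1$. By (E3) and (1), Theorem~\ref{criterion} applies to $(T_s)$ and $(u_s)$. This proves (2). Let $\mu$ be the measure obtained.

\smallskip
\emph{Step 6: proof of (3).} By \eqref{target} and \eqref{closeB}, we have
\begin{equation}\label{vanish}
\lim_{n\to\infty}T^ty^{(\langle n,k\rangle)}=0\qquad(k\ge1,\ t\ge m_k).
\end{equation}
Let $U$ be the open ball with centre $x_0$ and radius $2\eta$, and let $V$ be non-empty and open. Choose a compact set $K$ with $\mu(K)>1-\mu(V)$. Cover $K-x_0$ by the open balls of radius $\eta$ centred at $z_k$, $k\in\Gamma$, where $\Gamma$ is a finite set of integers greater than $1/\eta$.

Let $t\ge\max_{k\in\Gamma}m_k$. Since $\mu(T^{-t}V)=\mu(V)$, there is $x\in K$ with $T^tx\in V$. Pick $k\in\Gamma$ with $\|x-x_0-z_k\|<\eta$. By \eqref{target}, $x-y^{(\langle n,k\rangle)}\in U$ for all $n\ge k$. By \eqref{vanish}, $T^t$ maps this vector into $V$ when $n$ is large. Thus $T$ is mixing.
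\end{proof}

\begin{remark}
As a real Banach space, complex $\ell^1$ is isomorphic to real $\ell^1$. None of the three conclusions refers to the scalar field, so the theorem also holds on real $\ell^1$.
\end{remark}

\begin{remark}\label{moment}
The measure in Theorem~\ref{main} cannot have a finite first moment. Indeed, let $\nu\ne\delta_0$ be an invariant probability measure for an operator $T$, with $\int\|x\|\,d\nu<\infty$. For some Borel set $B$ the vector $z=\int_Bx\,d\nu$ is non-zero, and $\|T^tz\|\le\int\|x\|\,d\nu$ for all $t$. So $z$ is not hypercyclic.
\end{remark}

We conclude with two consequences. The argument for the first comes from \cite{BMPP}, and the conjugation in the second comes from \cite{Sh}.

\begin{corollary}
Let $T$ be the operator constructed in Theorem~\ref{main}, and let $N\ge2$.
\begin{enumerate}
\item Every non-zero vector is reiteratively hypercyclic for $T$.
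\item The direct sum of $N$ copies of $T$ is frequently hypercyclic. Moreover, there are $N$ disjoint frequently hypercyclic operators on $X$, none of which has a non-trivial closed invariant subset.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $z$ be frequently hypercyclic, let $U$ be non-empty and open, and put $A=\{t:T^tz\in U\}$. For each $n$, the orbit of any $x\ne0$ meets the neighbourhood $\bigcap_{t\in A,\,t\le n}T^{-t}U$ of $z$. So $\{t:T^tx\in U\}$ contains a translate of every initial segment of $A$, and has positive upper Banach density.

(2) We use the notation of the proof of Theorem~\ref{criterion}. Let $C=\{\omega\in\Omega:\omega_s=j\}$ be a cylinder. The image of $\PP|_C$ under $\Phi$ is invariant under $T^{N_s}$. It gives no mass to $0$, since almost every $\Phi(\omega)$ is hypercyclic. By Ansari's theorem \cite{An}, an operator and its positive powers have the same hypercyclic vectors. This image measure therefore has full support.

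For $g=(g_1,\dots,g_N)\in\Omega^N$, let $\mu_g$ be the law of $(\Phi(\omega+g_i))_{i\le N}$. It is an ergodic measure for the direct sum. Let $U_1,\dots,U_N$ be non-empty and open. The function $g\mapsto\mu_g(U_1\times\dots\times U_N)$ is continuous, by the continuity of translation in $L^1(\Omega)$. Its integral over a product of cylinders $C_1\times\dots\times C_N$ equals
\[\int_\Omega\prod_{i=1}^N\PP\big(\Phi^{-1}(U_i)\cap(\omega+C_i)\big)\,d\PP(\omega)>0.\]
Hence it is positive on a dense open set. Letting the $U_i$ range over a countable base, we deduce from Baire's theorem that some $\mu_g$ has full support. So the direct sum has a frequently hypercyclic vector $(x_1,\dots,x_N)$.

Each $x_i$ is non-zero. Choose $x^*\in X^*$ with $x^*(x_1)=1$ and $x^*(x_i)\ne0$ for all $i$. The operators $L_ix=x+x^*(x)(x_i-x_1)$ are invertible, and $L_ix_1=x_i$. Then $x_1$ is disjoint frequently hypercyclic for the operators $L_i^{-1}TL_i$, each of which is similar to $T$.
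\end{proof}

\section{Questions}

The $\ell^1$ norm is used in an essential way twice: in Lemma~\ref{psi}, and when infinitely many blocks $D_s$ share the same map $J_k$. Our proof therefore leaves the following case open.

\begin{question}
Is there a frequently hypercyclic operator without non-trivial closed invariant subsets on a Hilbert space, or on $c_0$?
\end{question}

The frequently hypercyclic vectors of an operator always form a meagre set \cite{Mo,BaRu}, so they cannot exhaust $X\setminus\{0\}$. We have seen that the reiteratively hypercyclic vectors can. The intermediate notion is not decided by our construction.

\begin{question}
Can every non-zero vector of a Banach space operator be upper frequently hypercyclic?
\end{question}

Finally, our measure is a factor of a group rotation.

\begin{question}
Can an operator without non-trivial closed invariant subsets have a weakly mixing invariant probability measure with full support?
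\end{question}

\begin{thebibliography}{99}

\bibitem{AnKa} D. V. Anosov and A. B. Katok, \textit{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{An} S. I. Ansari, \textit{Hypercyclic and cyclic vectors}, J. Funct. Anal. \textbf{128} (1995), 374--383.

\bibitem{BaGr} F. Bayart and S. Grivaux, \textit{Frequently hypercyclic operators}, Trans. Amer. Math. Soc. \textbf{358} (2006), 5083--5117.

\bibitem{BGMM} F. Bayart, S. Grivaux, \'E. Matheron, and Q. Menet, \textit{Hereditarily frequently hypercyclic operators and disjoint frequent hypercyclicity}, arXiv:2409.07103.

\bibitem{BaMa} F. Bayart and \'E. Matheron, \textit{Dynamics of linear operators}, Cambridge Tracts in Mathematics 179, Cambridge University Press, 2009.

\bibitem{BaRu} F. Bayart and I. Ruzsa, \textit{Difference sets and frequently hypercyclic weighted shifts}, Ergodic Theory Dynam. Systems \textbf{35} (2015), 691--709.

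\bibitem{BMPP} J. B\`es, Q. Menet, A. Peris, and Y. Puig, \textit{Recurrence properties of hypercyclic operators}, Math. Ann. \textbf{366} (2016), 545--572.

\bibitem{En} P. Enflo, \textit{On the invariant subspace problem for Banach spaces}, Acta Math. \textbf{158} (1987), 213--313.

\bibitem{GoSh} G. Godefroy and J. H. Shapiro, \textit{Operators with dense, invariant, cyclic vector manifolds}, J. Funct. Anal. \textbf{98} (1991), 229--269.

\bibitem{Gr} S. Grivaux, \textit{On the Hypercyclicity Criterion for operators of Read's type}, arXiv:1908.06712.

\bibitem{GMM} S. Grivaux, \'E. Matheron, and Q. Menet, \textit{Linear dynamical systems on Hilbert spaces: typical properties and explicit examples}, Mem. Amer. Math. Soc. \textbf{269} (2021).

\bibitem{GrRo} S. Grivaux and M. Roginskaya, \textit{A general approach to Read's type constructions of operators without non-trivial invariant closed subspaces}, Proc. Lond. Math. Soc. \textbf{109} (2014), 596--652.

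\bibitem{LiTz} J. Lindenstrauss and L. Tzafriri, \textit{Classical Banach spaces I}, Springer, 1977.

\bibitem{MMP} \"O. Martin, Q. Menet, and Y. Puig, \textit{Disjoint frequently hypercyclic pseudo-shifts}, J. Funct. Anal. \textbf{283} (2022), 109474.

\bibitem{Mc} C. McDiarmid, \textit{On the method of bounded differences}, Surveys in Combinatorics 1989, London Math. Soc. Lecture Note Ser. 141, 148--188.

\bibitem{Me} Q. Menet, \textit{Linear chaos and frequent hypercyclicity}, Trans. Amer. Math. Soc. \textbf{369} (2017), 4977--4994.

\bibitem{Mo} T. K. S. Moothathu, \textit{Two remarks on frequent hypercyclicity}, J. Math. Anal. Appl. \textbf{408} (2013), 843--845.

\bibitem{Re85} C. J. Read, \textit{A solution to the invariant subspace problem on the space $\ell_1$}, Bull. London Math. Soc. \textbf{17} (1985), 305--317.

\bibitem{Re88} C. J. Read, \textit{The invariant subspace problem for a class of Banach spaces, 2: Hypercyclic operators}, Israel J. Math. \textbf{63} (1988), 1--40.

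\bibitem{Sh} S. Shkarin, \textit{A short proof of existence of disjoint hypercyclic operators}, J. Math. Anal. Appl. \textbf{367} (2010), 713--715.

\bibitem{Tu} P. Tur\'an, \textit{On a new method of analysis and its applications}, Wiley, 1984.

\bibitem{H1} \textit{Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces}, preprint, arXiv:2612.11974.

\bibitem{H2} \textit{Invariant convex sets for operators without non-trivial invariant subspaces}, preprint, arXiv:2612.15738.

\end{thebibliography}
\end{document}
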